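\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathbf 1}
\newcommand{\bS}{\mathbf S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Almost everywhere convergence on surfaces]{An almost everywhere convergence theorem for spherical harmonics and spectral clusters on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

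\begin{abstract}
We prove that a spherical harmonic expansion $\sum f_k$ on $\mathbb S^2$ converges almost everywhere if $\sum(\log\log k)^7\|f_k\|_2^2<\infty$, in place of the classical weight $(\log k)^2$. The same holds for unit spectral clusters on every closed surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed smooth Riemannian surface and let $P=\sqrt{-\Delta}$. For $f\in L^2(M)$, define the unit spectral clusters and the partial sums
\[
f_k=\Id_{[k,k+1)}(P)f,\qquad \bS_\lambda f=\Id_{[0,\lambda)}(P)f .
\]
On the round sphere $f_k$ is the spherical harmonic of degree $k$, and Luzin's problem takes the following form.

\begin{conjecture}[Luzin's problem on $\mathbb S^2$]\label{conj}
For every $f\in L^2(\mathbb S^2)$, the series $\sum_kf_k$ converges to $f$ almost everywhere.
\end{conjecture}

On the circle this is Carleson's theorem \cite{Ca}. In higher dimensions, the summation of such expansions is one of the origins of restriction theory, and the $L^p$ side of that theory has advanced quickly. Wang and Wu combined refined decoupling with Kakeya estimates for shaded tubes to obtain the restriction estimate in $\R^3$ for $p>3+3/14$ \cite{WW1}, and later for $p>22/7$ \cite{WW2}. Proofs of the restriction and Bochner--Riesz conjectures in $\R^3$ were announced in 2026 \cite{O1,O2}.

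Those results tolerate a loss $R^\varepsilon$ at frequency $R$. They do not bear on Conjecture \ref{conj}, where orthogonality alone gives a loss $\log R$. Indeed, by the Rademacher--Menshov theorem, every orthogonal series with $\sum(\log k)^2\|f_k\|_2^2<\infty$ converges almost everywhere. To our knowledge no smaller weight has been published for $\mathbb S^2$. See Meaney \cite{Me} for manifolds, Carbery--Soria \cite{CS} for Fourier integrals, and \cite{Lu} for recent work on Luzin's problem on closed manifolds. For Fourier integrals along second-order lacunary radii, a $\log\log$ condition was obtained in \cite{CGMT}.

We replace the logarithm by a power of the iterated logarithm, for the full sequence of clusters.

\begin{theorem}\label{main}
Let $R\geq100$ and let $\Lambda\subset[0,R]$ be $1$-separated. For all $f\in L^2(M)$ and $t>0$,
\begin{equation}\label{main-est}
\big|\{\max_{\lambda\in\Lambda}|\bS_\lambda f|>t\}\big|\leq C_M(\log\log R)^7\,t^{-2}\|f\|_2^2 .
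\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
If $\sum_k(\log\log(k+100))^7\|f_k\|_2^2<\infty$, then $\sum_kf_k$ converges to $f$ almost everywhere. For every $f\in L^2(M)$, one has $\sum_{k<n}f_k=o((\log\log n)^{7/2})$ almost everywhere.
\end{corollary}

This falls short of Conjecture \ref{conj}, which needs \eqref{main-est} with no growth in $R$.

\smallskip

Let us describe the proof. At frequency $2^L$ a partial sum has $L$ pieces, one for each dyadic spectral resolution, and each piece is made of wave packets along geodesic tubes. We linearize the maximal function. The points whose cutoff lies in a given spectral interval then form a shading of the tubes. Lightly shaded tubes contribute little, by a weighted $L^2$ estimate. By a Kakeya estimate, the heavily shaded tubes through a typical point belong to only $L^{O(1)}$ spectral intervals.

One would now like to apply the Rademacher--Menshov argument to these $L^{O(1)}$ intervals. The difficulty is that they vary from point to point, which destroys orthogonality. We split $f$ into pieces, each attached to a block of scales, and use two methods. Inside its own block, a piece only meets cutoffs that are constant at the width of the tubes. Here Carleson's theorem applies along each geodesic. At shorter scales, the piece has few frequencies both at a point and along a tube, and we apply the Rademacher--Menshov argument twice.

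Several ideas are borrowed. Densities and counting functions are used as in Fefferman's proof of Carleson's theorem \cite{Fe}, and were combined with Kakeya estimates by Bateman--Thiele \cite{BT}. The second method is a relative of Bourgain's multi-frequency lemma \cite{Bo}. Lemma \ref{kakeya} is C\'ordoba's argument \cite{Co} (see \cite{MSS} for surfaces). Lemma \ref{weighted} is an estimate of Mizohata--Takeuchi type, proved with a Whitney decomposition as in \cite{TVV}. Euclidean versions with a better power of the density and a loss $R^\varepsilon$ are in \cite{CIW}.

\medskip
\noindent{\bf Organization of the paper.}
Section 2 reduces the problem to the plane and sets up wave packets. Section 3 proves the two estimates for shaded tubes, and Section 4 decomposes $f$. The two methods occupy Sections 5 and 6, and are combined in Section 7.

\medskip
\noindent{\bf Notations:}

\noindent$\bullet$ Implicit constants may depend on the metric. $L$ is a large integer and $N=2^L$.

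\noindent$\bullet$ An interval $I$ has center $c_I$, and $CI$ is its concentric dilate. $\cI_j$ is the partition of $[N,4N)$ into $2^j$ equal intervals, which are said to have \emph{level} $j$. The parent of $I$ is $\hat I$.

\noindent$\bullet$ At level $j$, tubes have length about $T=T_j=2^j/N$ and packets have width $\ell=\ell_j=2^{j/2}/N$. Thus $N\ell^2=T$. $\cQ_j$ is the grid of dyadic squares with side in $[\ell_j,2\ell_j)$.

\noindent$\bullet$ We put $j_0=\lceil200\log_2L\rceil$ and $j_1=L-j_0$. From Section 2.2 on, levels lie in $[j_0,j_1]$ unless stated otherwise.

\noindent$\bullet$ A term is \emph{negligible} at level $j$ if it is $O(2^{-Cj})$ times the norms of the inputs, with $C$ as large as we wish. This survives multiplication by $L^{O(1)}2^{O(j)}$. The quantity $e^{-cL^{3/2}}$ is negligible at every level.

\section{Preliminary tools}

\subsection{Reduction to the plane}

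Let $g$ be a smooth metric on $\R^2$ with $\det g=1$ that is Euclidean outside a compact set. Put
\[
H=-\Delta_g/N,\qquad U_s=e^{-isH}.
\]
The \emph{spectrum} of a function refers to $H$.

Fix an even $\kappa\geq0$ with $\int\kappa=1$, $\operatorname{supp}\hat\kappa\subset[-1,1]$ and $\kappa(r)\lesssim e^{-c|r|^{1/2}}$. Let $\kappa_j(r)=T_j\kappa(T_jr)$. For $I\in\cI_j$ define
\[
m_I=\Id_{(-\infty,c_I)}*\kappa_j,\qquad S_I=m_I(H),\qquad D_I=S_I-S_{\hat I}.
\]
Then $D_I=\int_{-T_j}^{T_j}d_I(s)U_s\,ds$ with $\|d_I\|_1\lesssim1$, and the multiplier of $D_I$ is negligible outside $L^3I$. By the spectral theorem and telescoping,
\begin{equation}\label{trivial}
\sum_{I\in\cI_j}\|D_Ih\|_2^2\lesssim\|h\|_2^2,\qquad
\Big\|\max_{j\leq k}\max_{I\in\cI_j}|S_Ih|\Big\|_2\lesssim(k+1)\|h\|_2 .
\end{equation}

\begin{proposition}\label{prop}
Let $G\subset\R^2$ have finite measure, and let $x\mapsto I(x)\in\cI_L$ be measurable. There is $G'\subset G$ with $|G'|\geq|G|/2$ such that, for all $f$,
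\[
\|S_{I(x)}f(x)\|_{L^2(G')}\lesssim(\log L)^{7/2}\|f\|_2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} from Proposition \ref{prop}]
Call two families of multipliers \emph{equivalent} if the sum of the squares of their differences is bounded. The associated maximal functions then differ by a function of $L^2$ norm $O(\|f\|_2)$.

We first prove \eqref{main-est} on $(\R^2,g)$. Take $G=\{\max_{I\in\cI_L}|S_If|>t\}$ and let $I(x)$ attain the maximum. The proposition gives $|G|\lesssim(\log L)^7t^{-2}\|f\|_2^2$. For $\lambda\in\Lambda\cap[N,2N)$, the numbers $\lambda^2/N$ are $2$-separated. So the corresponding operators $\bS_\lambda$ are equivalent to the $S_I$ with $\lambda^2/N\in I\in\cI_L$. Hence
\begin{equation}\label{block}
\Big|\Big\{\max_{\lambda\in\Lambda\cap[N,2N)}|\bS_\lambda f-\bS_Nf|>t\Big\}\Big|\lesssim(\log L)^7t^{-2}\|\Id_{[N,2N)}(P)f\|_2^2 .
\end{equation}
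The family $(\bS_{2^i})_{i\geq0}$ is equivalent to $(e^{4^{-i}\Delta})_{i\geq0}$, whose maximal function is bounded on $L^2$ \cite{St}. Summing \eqref{block} over dyadic $N\leq R$ proves \eqref{main-est}, since only $O(1)$ elements of $\Lambda$ correspond to bounded $L$.

On $M$, the family $(\bS_\lambda)_{\lambda\in\Lambda}$ is equivalent to $((\Id_{[-\lambda,\lambda]}*\rho)(P))_{\lambda\in\Lambda}$. Here $\rho$ is an even Schwartz function with integral $1$ and $\operatorname{supp}\hat\rho\subset(-\varepsilon,\varepsilon)$. These operators are superpositions of $\cos(sP)$ with $|s|<\varepsilon$. By a partition of unity and finite propagation speed, we may work in a single chart. Choose coordinates with $\det g=1$, and extend the metric to $\R^2$ as $\exp(\zeta\log g)$ with a cutoff $\zeta$. The same equivalence on $\R^2$ returns us to the case already treated.
\end{proof}

\subsection{Wave packets}

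Fix a level $j$. For $z=(y,\eta)\in\R^4$, let
\[
\phi_z(x)=\pi^{-1/2}\ell^{-1}e^{i\eta\cdot x-|x-y|^2/2\ell^2},\qquad dz=(2\pi)^{-2}dy\,d\eta .
\]
The map $h\mapsto\ip{h}{\phi_z}$ is an isometry into $L^2(dz)$. Let $\cZ=\{N/2\leq|\eta|_{g(y)}\leq3N\}$. For $z\in\cZ$, denote by $(y(s),\eta(s))$ its orbit under the Hamiltonian $|\eta|_g^2/N$. The curve $y(s)$ is a geodesic of speed $\sim1$, and the flow preserves $dz$.

\begin{lemma}\label{packets}
{\rm(a)} If $h$ has spectrum in $[N/2,5N]$, then $\ip{h}{\phi_z}$ is negligible in $L^2(\R^4\setminus\cZ)$.

{\rm(b)} For $z\in\cZ$ and $|s|\leq20T$, we have $U_s\phi_z=\psi_{z,s}+r_{z,s}$, where
\[
\psi_{z,s}(x)=\ell^{-1}e^{i\eta(s)\cdot x}\,b_{z,s}\big((x-y(s))/\ell\big).
\]
The functions $b_{z,s}$ and $\hat b_{z,s}$, and each of their derivatives, are uniformly $O(e^{-c|\cdot|^2})$. The norm $\|(1+|x-y|/T)^{10}r_{z,s}\|_2$ is negligible.
\end{lemma}

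\begin{proof}
Measure space and time in units of $T$, and put $\hbar=2^{-j}$. The rescaled metrics are uniformly elliptic and bounded in $C^\infty$. The operator $H/N$ becomes $-\hbar^2\Delta$, the group $U_s$ becomes its semiclassical propagator, and $\phi_z$ becomes a standard coherent state.

Part (a) is now the semiclassical functional calculus \cite[Ch.~8]{DS}. Part (b) is the theorem on propagation of coherent states \cite{CR}: for bounded times, the solution is a polynomial times a complex Gaussian, up to any prescribed power of $\hbar$. This approximate solution solves the equation to that order in weighted Sobolev norms too. The weighted bound on $r_{z,s}$ then follows from Duhamel's formula, on commuting the propagator with the coordinate functions.
\end{proof}

The part of $\cZ$ above a square of side $T$ has measure $O(4^j)$. Apply Cauchy--Schwarz on each such part, and use the weight in (b) to sum. This shows that $\int_\cZ a(z)r_{z,s}\,dz$ is negligible in $L^2$ for $a\in L^2(\cZ)$. In the same way,
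\begin{equation}\label{local}
\Big\|\int_\cZ a(z)U_s\phi_z\,dz\Big\|_{L^2(X)}\text{ is negligible if }\dist(y(s),X)\geq L\ell\text{ whenever }a(z)\neq0.
\end{equation}

\subsection{Local orthogonality}

For $Q\in\cQ_j$ put $\omega_Q(y)=e^{-\dist(y,Q)/\ell}$, so that $\sum_Q\omega_Q\lesssim1$.

\begin{lemma}\label{orth}
Let $h$ have spectrum in $[N/2,5N]$, and let $\cQ\subset\cQ_j$. Up to a negligible term,
\[
\sum_{Q\in\cQ}\int_Q|h|^2\lesssim\frac1T\int_{-T}^T\int_\cZ\sum_{Q\in\cQ}\omega_Q(y(s))\,|\ip{h}{U_s\phi_z}|^2\,dz\,ds .
\]
\end{lemma}

\begin{proof}
Fix $s$ and expand $U_{-s}h$ in the $\phi_z$. This gives $h=\int_\cZ\ip{h}{U_s\phi_z}\psi_{z,s}\,dz$, with an error negligible in $L^2(\R^2)$. Let $\zeta$ be a bump function adapted to $2Q$ and equal to $1$ on $Q$. Integration by parts gives
\[
|\ip{\zeta\psi_{z,s}}{\zeta\psi_{z',s}}|\lesssim\omega_Q(y(s))\,\omega_Q(y'(s))\,(1+\ell|\eta(s)-\eta'(s)|)^{-3}.
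\]
Since the flow preserves measure, the integral of the right side in $z'$ is $O(\omega_Q(y(s)))$. Apply Schur's test, sum in $Q$, and average in $s$.
\end{proof}

The coefficients in this lemma turn spectral multipliers into Fourier multipliers in one variable. Let $h$ have bounded spectrum, and put
\[
F_z(s)=\Id_{[-3T,3T]}(s)\ip{h}{U_s\phi_z}.
\]
For the multipliers $m$ used below, $\hat m$ is supported in $[-T,T]$. Therefore
\begin{equation}\label{oneD}
\ip{m(H)h}{U_s\phi_z}=m(-i\partial_s)F_z(s)\quad(|s|\leq T),\qquad\int\|F_z\|_{L^2(\R)}^2\,dz=6T\|h\|_2^2 .
\end{equation}

\subsection{A Rademacher--Menshov lemma}

A \emph{run} in a finite ordered set $\cJ$ is a set of consecutive elements. For a sequence $(a_J)_{J\in\cJ}$ and a run $\gamma$, put $a_\gamma=\sum_{J\in\gamma}a_J$. Let $V(a)$ be the maximum of $(\sum_{\gamma\in\cP}|a_\gamma|^2)^{1/2}$ over all partitions $\cP$ of $\cJ$ into runs.

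\begin{lemma}\label{RM}
Let $\cA\subset\cJ$ with $\#\cA\leq2^n$, $n\geq1$. There are partitions $\cP_0,\dots,\cP_n$ of $\cJ$ into runs such that, for every sequence $a$,
\[
V(a)\lesssim\sum_{i=0}^n\Big(\sum_{\gamma\in\cP_i}|a_\gamma|^2\Big)^{1/2}+n\sum_{J\notin\cA}|a_J| .
\]
\end{lemma}

\begin{proof}
Cut $\cA$ into consecutive groups of $2^i$ elements, the last one possibly shorter. Every run of $\cA$ is a disjoint union of at most two groups for each $i$. By Minkowski's inequality, the claim holds for sequences supported in $\cA$. Extend each of these partitions to $\cJ$ and use the triangle inequality.
\end{proof}

\section{Two estimates for shaded tubes}

Fix a level $j$. For $z\in\cZ$, let $Y_z$ be the open $L^2\ell$-neighborhood of $\{y(s):|s|\leq20T\}$. Then $|Y_z|\sim L^2\ell T$.

Partition $\cZ$ into \emph{patches}, on which $y$ lies in a square of side $T$ and $\eta$ lies in a square of side $c_1N$. Here $c_1$ is a small constant. The tubes of a patch lie in a ball of radius $O(T)$, and these balls have bounded overlap.

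Within a patch, choose orthonormal coordinates $(t,v)$ centered in this ball so that the geodesics are graphs $v=\Gamma_z(t)$, $|t|\leq CT$, with $|\dot\Gamma_z|\leq1/2$. All the $\Gamma_z$ solve one smooth second-order equation. Put $p(z)=(\Gamma_z(0)/T,\dot\Gamma_z(0))$. By Gronwall's inequality,
\begin{equation}\label{gronwall}
T^{-1}|\Gamma_z(t)-\Gamma_{z'}(t)|+|\dot\Gamma_z(t)-\dot\Gamma_{z'}(t)|\sim|p(z)-p(z')|,\qquad|t|\leq CT.
\end{equation}

\subsection{A Kakeya estimate}

\begin{lemma}\label{kakeya}
Let $A\subset\R^2$ be measurable. The union of the tubes $Y_z$ with $|A\cap Y_z|>\delta|Y_z|$ has measure $\lesssim L\delta^{-2}|A|$.
\end{lemma}

\begin{proof}
It suffices to treat one patch, with $A$ replaced by its part in the associated ball. Put $w=L^2\ell$ and $\rho=|p(z)-p(z')|$. If $\rho\geq Cw/T$ and the two tubes meet, then by \eqref{gronwall} their slopes differ by $\sim\rho$ at the meeting point. This remains true for all $t$, because $|\ddot\Gamma_z-\ddot\Gamma_{z'}|\lesssim\rho$ and $T$ is small. Hence $|Y_z\cap Y_{z'}|\lesssim w^2/\rho$.

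Fix $t$. In the slice of the union at $t$, take a maximal $C'w$-separated set $v_1<\dots<v_n$, with $C'$ large. For each $i$, choose one of the tubes $Y_i$ containing $(t,v_i)$. By \eqref{gronwall}, $|Y_i\cap Y_k|\lesssim wT/(1+|i-k|)$. By Cauchy--Schwarz,
\[
(n\delta wT)^2\lesssim|A|\sum_{i,k}|Y_i\cap Y_k|\lesssim|A|\,nLwT .
\]
So the slice has length $\lesssim nw\lesssim L\delta^{-2}|A|/T$. Now integrate in $t$.
\end{proof}

\subsection{A bilinear estimate}

The next lemma is a variable coefficient form of the familiar gain of half a derivative for products of free waves.

\begin{lemma}\label{bilinear}
There is $c_0>0$ with the following property. Let $I\in\cI_j$, let $u,u'$ have spectrum in $L^3I$, and let $w\in L^2$ have Fourier support in $\{|\xi|\leq c_0N\}$. Then
\[
\Big|\int wu\overline{u'}\Big|\lesssim L^4N^{1/2}T^{-1}\|w\|_{\dot H^{-1/2}}\|u\|_2\|u'\|_2 .
\]
\end{lemma}

\begin{proof}
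With respect to $P=\sqrt{-\Delta_g}$, both functions have spectrum within $1/T'$ of some $\lambda\sim N$, where $T'\sim L^{-3}T$. Take an even Schwartz function $\chi\geq\Id_{[-1,1]}$ with $\operatorname{supp}\hat\chi\subset[-1,1]$. Let $\mathcal K$ be the kernel of the nonnegative operator $X=\chi(T'(P-\lambda))+\chi(T'(P+\lambda))$. The integral to be estimated is at most $\|X^{1/2}wX^{1/2}\|_{HS}\|u\|_2\|u'\|_2$, and
\[
\|X^{1/2}wX^{1/2}\|_{HS}^2=\iint w(x)\overline{w(x')}\,|\mathcal K(x,x')|^2\,dx\,dx' .
\]

Let $d=d_g(x,x')$. We use the standard description of $\mathcal K$ given by the Hadamard parametrix and stationary phase \cite{So}. It vanishes for $d>T'$ and is $O(N/T')$ everywhere. For $d\geq1/N$,
\[
\mathcal K=\sum_\pm e^{\pm i\lambda d}a_\pm,\qquad|\partial^\beta a_\pm|\lesssim_\beta(N/T')(Nd)^{-1/2}d^{-|\beta|}.
\]
Split $|\mathcal K|^2$ smoothly into pieces $k_r$ supported where $d\sim r$, for dyadic $1/N\leq r\lesssim T'$. The first piece covers $d\lesssim1/N$. By Schur's test, $k_r$ defines an operator of norm $O(Nr/T'^2)$.

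Let $w_\mu$ have Fourier support in $\{\mu\leq|\xi|\leq c_0N\}$. We claim that
\begin{equation}\label{kr}
\|k_rw_\mu\|_2\lesssim(Nr/T'^2)(1+\mu r)^{-2}\|w_\mu\|_2 .
\end{equation}
We may assume $\mu r\geq1$. Then $k_r=b_0+\sum_\pm e^{\pm2i\lambda d}b_\pm$, where each amplitude satisfies $|\partial^\beta b|\lesssim NT'^{-2}r^{-1-|\beta|}$. For $b_0$, write $w_\mu$ as the Euclidean Laplacian of a function of norm at most $\mu^{-2}\|w_\mu\|_2$, and integrate by parts.

For $b_\pm$, write $w_\mu=\varphi_N*w_\mu$, where $\hat\varphi_N$ is a bump function supported in $\{|\xi|\leq2c_0N\}$. If $c_0$ is small, the phase $\pm2\lambda d(x,x')+x'\cdot\xi$ has gradient $\gtrsim N$ in $x'$. So the convolution of the kernel with $\varphi_N$ is $O(NT'^{-2}r^{-1}(Nr+N|x-x'|)^{-10})$. This proves \eqref{kr}.

Summing in $r$ gives $\|X^{1/2}w_\mu X^{1/2}\|_{HS}^2\lesssim NT'^{-2}\mu^{-1}\|w_\mu\|_2^2$. For frequencies $|\xi|\leq1/T'$, the same bound holds with $\mu=1/T'$, by Schur's test alone. Adding the $O(L)$ dyadic pieces of $w$ finishes the proof.
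\end{proof}

\subsection{Lightly shaded tubes}

\begin{lemma}\label{weighted}
Let $I\in\cI_j$ and $\delta\geq2^{-j}$. Suppose that $a\in L^2(\cZ)$ vanishes unless $|A\cap Y_z|\leq\delta|Y_z|$. Then
\[
\Big\|D_I\int_\cZ a(z)\phi_z\,dz\Big\|_{L^2(A)}\lesssim L^5\delta^{1/4}\|a\|_2 .
\]
\end{lemma}

\begin{proof}
By \eqref{local}, we may assume that $a$ is supported in one patch. For a subset $Z$ of the patch, put $u_Z=D_I\int_Za(z)\phi_z\,dz$. Then $\|u_Z\|_2\lesssim\|a\|_{L^2(Z)}$, and $u_Z$ has spectrum in $L^3I$ up to a negligible error.

Let $\alpha_0\sim L^3\ell/T$ be dyadic. Make a Whitney decomposition of the pairs $(p(z),p(z'))$ into products $\tau\times\tau'$ of dyadic squares of side $\alpha$, where $\alpha_0\leq\alpha\lesssim1$. A product is either \emph{separated}, with $\dist(\tau,\tau')\sim\alpha$, or \emph{adjacent}, with $\alpha=\alpha_0$ and $\dist(\tau,\tau')=0$. Each square has $O(1)$ partners. We identify $\tau$ with $p^{-1}(\tau)$. There are $O(L)$ values of $\alpha$, so it suffices to prove
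\begin{equation}\label{pair}
\Big|\int_Au_\tau\overline{u_{\tau'}}\Big|\lesssim L^8\delta^{1/2}\|a\|_{L^2(\tau\cup\tau')}^2 .
\end{equation}

Fix a geodesic $\Gamma$ from $\tau$. Divide the region $|t|\leq CT$ into cells $O$, on which $t$ ranges over an interval of length $L\ell/\alpha$ and $v-\Gamma(t)$ over an interval of length $L\ell$. Thus $|O|=L^2\ell^2/\alpha$. Write $z\sim O$ if $O$ comes within $L\ell$ of $\{y(s):|s|\leq T\}$. For $z\in\tau\cup\tau'$ we have $|\dot\Gamma_z-\dot\Gamma|\lesssim\alpha$, so $z\sim O$ implies $O\subset Y_z$. Let $Z\subset\tau$ and $Z'\subset\tau'$ consist of the $z\sim O$. By \eqref{local}, on $O$ we may replace $u_\tau,u_{\tau'}$ by $u_Z,u_{Z'}$.

Up to negligible terms, $u_Z\overline{u_{Z'}}$ is a superposition of products $\psi_{z,s}\overline{\psi_{z',s'}}$ with $|y(s)-y'(s')|\lesssim L\ell$. The Fourier transform of such a product is negligible outside the $O(L/\ell)$-neighborhood of $\eta(s)-\eta'(s')$. This vector has length at most $c_0N/2$ if $c_1$ is small.

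In the separated case, \eqref{gronwall} and $\alpha T\gtrsim L^3\ell$ show that the two directions differ by $\gtrsim\alpha$. Hence $|\eta(s)-\eta'(s')|\gtrsim\alpha N\gtrsim L^3/\ell$. We may therefore replace $\Id_{A\cap O}$ by its Fourier projection $w$ to $\{c\alpha N\leq|\xi|\leq c_0N\}$. This function satisfies $\|w\|_{\dot H^{-1/2}}^2\lesssim|A\cap O|/(\alpha N)$.

In the adjacent case we project to $\{|\xi|\leq c_0N\}$. Since $O$ has vertical slices of length $L\ell$,
\[
\|w\|_{\dot H^{-1/2}}^2\lesssim\iint_{(A\cap O)^2}\frac{dx\,dx'}{|x-x'|}\lesssim L^2\ell\,|A\cap O|\sim\frac{L^5|A\cap O|}{\alpha N}.
\]

In both cases $\|w\|_\infty\lesssim2^j$, so the errors stay negligible. Lemma \ref{bilinear} now gives, up to such errors,
\[
\Big|\int_{A\cap O}u_\tau\overline{u_{\tau'}}\Big|\lesssim\frac{L^6}{\ell T}\,|O|^{1/2}|A\cap O|^{1/2}\int_{Z\cup Z'}|a|^2 .
\]
For each $z$ with $a(z)\neq0$, Cauchy--Schwarz yields
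\[
\sum_{O:\,z\sim O}|O|^{1/2}|A\cap O|^{1/2}\leq|Y_z|^{1/2}|A\cap Y_z|^{1/2}\lesssim\delta^{1/2}L^2\ell T .
\]
Summing over the $2^{O(j)}$ relevant cells proves \eqref{pair}.
\end{proof}

\section{Sorting the function by scale}

We begin the proof of Proposition \ref{prop}. Normalize $\|f\|_2=1$, and set
\[
\sigma=L^{-32},\qquad\sigma'=L^{-120},\qquad K=L^{300}.
\]

\subsection{Shadings and the good set}

For $I\in\cI_j$ let $E_I=\{x\in G:I(x)\subset I\}$. Let $A_I^0$ be the union of the squares $Q\in\cQ_j$ with $|E_I\cap Q|>\sigma|Q|$. Define
\[
A_I=\bigcup_{I'\subset I}A_{I'}^0,\qquad Z_I=\{z\in\cZ:|A_I\cap Y_z|>\sigma'|Y_z|\},\qquad\Sigma_I=\bigcup_{z\in Z_I}Y_z,
\]
where the tubes are those of level $j$. The set $A_I$ is a union of squares of $\cQ_j$, and $A_{I'}\subset A_I$ if $I'\subset I$.

At each level the sets $E_I$ partition $G$. Hence $\sum_I|A_I|\lesssim L^2\sigma^{-1}|G|$, and Lemma \ref{kakeya} gives $\sum_I|\Sigma_I|\lesssim L^{275}|G|$. For large $L$, the set
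\begin{equation}\label{good}
G'=\Big\{x\in G:\sum_I\big(\Id_{A_I}(x)+\Id_{\Sigma_I}(x)\big)\leq K\Big\}
\end{equation}
therefore has measure at least $|G|/2$.

The set $E_I\setminus A_I$ has density at most $\sigma$ in every square of $\cQ_j$, and hence density $O(\sigma)$ in every $Y_z$. Apply Lemma \ref{weighted} to the coefficients of $\Id_{L^3I}(H)f$, using Lemma \ref{packets}(a). The intervals $L^3I$ overlap $O(L^3)$ times. Thus
\begin{equation}\label{E1}
\cE_1:=\sum_{j_0<j\leq j_1}\Big(\sum_{I\in\cI_j}\Id_{E_I\setminus A_I}|D_If|^2\Big)^{1/2}\quad\text{has}\quad\|\cE_1\|_2\lesssim L^{15/2}\sigma^{1/4}\leq1 .
\end{equation}

\subsection{The decomposition}

For $j_0\leq i\leq j_1$, define the nonnegative operators
\[
W_i=\sum_{i<j\leq j_1}\sum_{I\in\cI_j}D_I\Id_{A_I}D_I,\qquad\Pi_i=1-\sigma(W_i+\sigma)^{-1}.
\]
Informally, $\Pi_if$ is the part of $f$ that the shadings detect at levels above $i$. A \emph{block} is an interval $B=[p,q]\subset[j_0,j_1]$ of the form $[n2^v,(n+1)2^v]$, with integers $n,v\geq0$. Put $f_B=(\Pi_p-\Pi_q)f$.

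\begin{lemma}\label{decomp}
{\rm(a)} For every $v$, $\sum_{|B|=2^v}\|f_B\|_2^2\leq1$.

{\rm(b)} The function
\[
\cE_2=\sum_{j_0\leq i<j\leq j_1}\Big(\sum_{I\in\cI_j}\Id_{A_I}|D_I(1-\Pi_i)f|^2\Big)^{1/2}
\]
satisfies $\|\cE_2\|_2\leq1$.

{\rm(c)} If $B=[p,q]$, then $f_B=\sum_{j>p}\sum_{I\in\cI_j}D_I(\Id_{A_I}h_I)$ with $\sum_I\|h_I\|_2^2\leq4\sigma^{-1}$.
\end{lemma}

\begin{proof}
The $W_i$ decrease with $i$, and inversion reverses the order of positive operators. So $1\geq\Pi_{j_0}\geq\dots\geq\Pi_{j_1}=0$. Hence $\|f_B\|_2^2\leq\ip{(\Pi_p-\Pi_q)f}{f}$, which telescopes to give (a).

For (b), note that for each $i$,
\[
\sum_{j>i}\sum_{I\in\cI_j}\|\Id_{A_I}D_I(1-\Pi_i)f\|_2^2=\ip{\sigma^2W_i(W_i+\sigma)^{-2}f}{f}\leq\sigma .
\]

For (c), write $\Pi_if=W_i(W_i+\sigma)^{-1}f$. This has the required form with $h_I=\Id_{A_I}D_I(W_i+\sigma)^{-1}f$, and $\sum\|h_I\|_2^2=\ip{W_i(W_i+\sigma)^{-2}f}{f}\leq\sigma^{-1}$. Take $i=p$ and $i=q$, and subtract.
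\end{proof}

\section{First method: locally constant cutoffs}

If the cutoff is constant at the width of the tubes, there is no loss. We use the Carleson--Hunt theorem \cite{Ca,Hu}: the operator $F\mapsto\sup_c|\Id_{(-\infty,c)}(-i\partial_s)F|$ is bounded on $L^2(\R)$.

\begin{lemma}\label{first}
Let $p<q$. For each $I\in\cI_p$, let $J(I,x)\in\cI_q$ be a subinterval of $I$ that is constant in $x$ on every square of $\cQ_q$. Then
\[
\sum_{I\in\cI_p}\int|(S_{J(I,x)}-S_I)h(x)|^2\,dx\lesssim\|h\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $h^I=\Id_{3I}(H)h$ and $e_I=\Id_{(-\infty,c_I)}$. The decay of $\kappa$ gives
\[
\sum_{I\in\cI_p}\Id_{\R\setminus3I}\Big(|m_I-e_I|^2+\sum_{J\in\cI_q,\,J\subset I}|m_J-e_I|^2\Big)\lesssim1 .
\]
So the functions $h-h^I$ contribute $O(\|h\|_2^2)$ in total. Since $\sum_I\|h^I\|_2^2\lesssim\|h\|_2^2$ and $\|S_I\|\leq1$, it remains to show that $\|S_{J(I,x)}h^I\|_2\lesssim\|h^I\|_2$.

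For each $J$, apply Lemma \ref{orth} at level $q$ to $S_Jh^I$ and the squares on which $J(I,x)=J$. Form $F_z$ from $h^I$ as in \eqref{oneD}. Summing in $J$ and using $\sum_Q\omega_Q\lesssim1$, we get
\[
\int|S_{J(I,x)}h^I(x)|^2\,dx\lesssim\frac1{T_q}\int_\cZ\int_\R\max_J|m_J(-i\partial_s)F_z(s)|^2\,ds\,dz+\|h^I\|_2^2 .
\]
Each $m_J$ is an average of indicators of half-lines. The Carleson--Hunt theorem and \eqref{oneD} bound the right side by $O(\|h^I\|_2^2)$.
\end{proof}

\section{Second method: few frequencies}

The second method treats $f_B$ at the levels below its block. For $B=[p,q]$, put
\[
\mathcal M_B=\max_{j_0\leq j\leq p}\ \max_{I\in\cI_j}|S_If_B| .
\]

\begin{lemma}\label{second}
We have $\|\mathcal M_B\|_{L^2(G')}\lesssim(\log L)^2\|f_B\|_2+L^{-5}$.
\end{lemma}

The rest of this section proves the lemma.

\subsection{Removing the lightly shaded tubes}

Take $h_I$ from Lemma \ref{decomp}(c). For $I\in\cI_j$ with $j>p$, use the packets of level $j$ to define
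\[
v_I=D_I(\Id_{A_I}h_I),\qquad v_I'=\int_{Z_I}\ip{v_I}{\phi_z}\phi_z\,dz .
\]
The dual form of Lemma \ref{weighted} with $\delta=\sigma'$, together with Lemma \ref{packets}(a), gives $\|v_I-v_I'\|_2\lesssim L^{-25}\|h_I\|_2$.

Let $\theta_I=\Id_{2L^3I}*\kappa_j$. Up to negligible errors, $\theta_I$ equals $1$ on $L^3I$ and vanishes outside $3L^3I$. Put
\[
u_I=(\Id_{3L^3I}\theta_I)(H)v_I',\qquad u=\sum_Iu_I .
\]
The intervals $3L^3I$ of all levels overlap $O(L^4)$ times. Hence
\[
\|f_B-u\|_2\lesssim L^2L^{-25}\sigma^{-1/2}=L^{-7}.
\]
By \eqref{trivial}, it suffices to prove the lemma with $u$ in place of $f_B$.

For $|s|\leq10T_j$, the function $U_s\theta_I(H)v_I'$ is a superposition of packets $U_{s'}\phi_z$ with $z\in Z_I$ and $|s'|\leq11T_j$. Their centers are at distance at least $L^2\ell_j$ from the complement of $\Sigma_I$. By \eqref{local}, for these $s$,
\begin{equation}\label{shadow}
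U_su_I\text{ is negligible in }L^2\big(\{x:\dist(x,\R^2\setminus\Sigma_I)\leq L^2\ell_j/2\}\big).
\end{equation}

\subsection{Reduction to one level}

From now on $T$, $\ell$, the packets and the word negligible refer to level $p$. Extend $\cI_p$ to a grid of equal intervals on $\R$, and put $\beta_J=\Id_J*\kappa_p$. These functions are nonnegative and sum to $1$. Let $\cJ$ consist of the grid intervals contained in $[N/2,5N]$. The sum of the remaining $\beta_J$ is negligible on the spectrum of $u$. Let
\[
\mathcal V(x)=V\big((\beta_J(H)u(x))_{J\in\cJ}\big).
\]

For $I\in\cI_j$ with $j\leq p$, the mean value theorem gives
\[
\Big|m_I(r)-\sum_Jm_I(c_J)\beta_J(r)\Big|\lesssim2^{j-p}(1+T_j|r-c_I|)^{-2},
\]
where $J$ runs over the whole grid. The squares of the right sides have a bounded sum over all such $I$. Also $m_I$ is monotone with values in $[0,1]$, so summation by parts gives $|\sum_{J\in\cJ}m_I(c_J)\beta_J(H)u|\leq\mathcal V$. It therefore suffices to prove, up to a negligible term,
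\begin{equation}\label{Vgoal}
\int_{G'}\mathcal V^2\lesssim(\log L)^4\|u\|_2^2 .
\end{equation}

Let $\cQ$ be the set of squares of $\cQ_p$ that meet $G'$, and choose $x_Q\in Q\cap G'$. Let $\cA(Q)$ consist of the $J\in\cJ$ lying within $10L^3|J|$ of some $I$ of level greater than $p$ with $x_Q\in\Sigma_I$. By \eqref{good}, $\#\cA(Q)\lesssim L^3K$.

Let $\Omega_J$ be the union of the balls of radius $L^2\ell/2$ about the points $x_Q$ with $J\notin\cA(Q)$. Then
\begin{equation}\label{sparse}
U_s\beta_J(H)u\text{ is negligible in }L^2(\Omega_J)\text{ for }|s|\leq5T.
\end{equation}
Indeed, if $I$ is farther than $10L^3|J|$ from $J$, then $\beta_J(H)u_I$ is negligible in $L^2(\R^2)$. For any other $I$, the centers of the balls of $\Omega_J$ lie outside $\Sigma_I$. Then \eqref{shadow} applies, because $\beta_J(H)$ is a superposition of the $U_{s'}$ with $|s'|\leq T$.

\subsection{Orthogonality on squares}

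On each $Q\in\cQ$, apply Lemma \ref{RM} with $\cA(Q)$. This gives $O(\log L)$ partitions $\cP_i(Q)$. The terms $J\notin\cA(Q)$ are negligible by \eqref{sparse}. Next, for each of the $O(4^p)$ runs $\gamma$, apply Lemma \ref{orth} to $\beta_\gamma(H)u$ and the squares whose $i$-th partition contains $\gamma$. Form $F_z$ from $u$, and let $\mathcal V_z(s)=V((\beta_J(-i\partial_s)F_z(s))_{J\in\cJ})$. Up to negligible terms,
\begin{align}
\int_{G'}\mathcal V^2&\lesssim\log L\sum_{Q\in\cQ}\sum_i\sum_{\gamma\in\cP_i(Q)}\int_Q|\beta_\gamma(H)u|^2\nonumber\\
&\lesssim\frac{(\log L)^2}T\int_{-T}^T\int_\cZ\sum_{Q\in\cQ}\omega_Q(y(s))\,\mathcal V_z(s)^2\,dz\,ds .\label{squares}
\end{align}

\subsection{Orthogonality along geodesics}

Let $\cZ'$ be the set of $z\in\cZ$ for which there are $s_0\in\ell\mathbb Z\cap[-T,T]$ and $Q\in\cQ$ with $|y(s_0)-x_Q|\leq L^2\ell/4$. Outside $\cZ'$, the weight in \eqref{squares} is $O(e^{-cL^2})$, and the contribution is negligible.

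For $z\in\cZ'$, let $(s_0,Q(z))$ be the first such pair in a fixed enumeration. The point is that $\cA(Q(z))$ controls the frequencies along the entire tube. For $|s|\leq T$, unitarity gives
\[
\beta_J(-i\partial_s)F_z(s)=\ip{U_{s_0-s}\beta_J(H)u}{U_{s_0}\phi_z}.
\]
If $J\notin\cA(Q(z))$, then $y(s_0)$ is at distance at least $L^2\ell/4$ from the complement of $\Omega_J$. Fix $J$, $s$ and $s_0$. By \eqref{sparse} and the dual form of \eqref{local}, the right side is negligible in $L^2(dz)$ on the set of such $z$. There are only $2^{O(p)}$ pairs $(J,s_0)$.

We may thus apply Lemma \ref{RM} to $\mathcal V_z(s)$ with the partitions $\cP_i(Q(z))$, which do not depend on $s$. For each partition we have $\sum_\gamma\beta_\gamma^2\leq1$. By Plancherel's theorem in $s$ and \eqref{oneD}, up to a negligible term,
\[
\frac1T\int_{\cZ'}\int_{-T}^T\mathcal V_z(s)^2\,ds\,dz\lesssim\frac{(\log L)^2}T\int\|F_z\|_2^2\,dz\lesssim(\log L)^2\|u\|_2^2 .
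\]
Together with \eqref{squares} and $\sum_Q\omega_Q\lesssim1$, this proves \eqref{Vgoal}, and hence Lemma \ref{second}.

\section{Wrap up}

\subsection{Choosing the blocks}

Let $n_I(x)$ be the number of intervals $I'\subset I$ with $x\in A_{I'}$. If $I\in\cI_j$, then $n_I$ is constant on each square of $\cQ_j$.

For a block $B=[p,q]$ and $I\in\cI_p$, let $J(I,x)$ be the subinterval of $I$ of level $q$ with the largest $n_J(x)$, taking the leftmost in case of a tie. Put
\[
\mathcal X_B(x)^2=\sum_{I\in\cI_p}|(S_{J(I,x)}-S_I)f_B(x)|^2+\sum_{J\in\cI_q}|D_Jf_B(x)|^2 .
\]
By Lemma \ref{first} and \eqref{trivial},
\begin{equation}\label{XB}
\|\mathcal X_B\|_2\lesssim\|f_B\|_2 .
\end{equation}

Fix $x\in G'$, and let $I_j$ be the interval of level $j$ containing $I(x)$. Let $k\in[j_0,j_1]$ be the largest level with $x\in A_{I_k}$, or $k=j_0$ if there is none. If $k>j_0$, then
\[
K\geq n_{I_{j_0}}(x)\geq\dots\geq n_{I_k}(x)\geq1 .
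\]
So $\lfloor\log_2n_{I_j}(x)\rfloor$ changes $O(\log L)$ times on $[j_0,k]$. Cut $[j_0,j_1]$ into the stretches of $[j_0,k]$ on which this number is constant, the unit steps between them, and $[k,j_1]$. Write each part as a union of blocks, with at most two of each length.

We obtain a partition $\mathcal B(x)$ of $[j_0,j_1]$ with $O(\log L)$ blocks of each length. Let $[p,q]\in\mathcal B(x)$ with $q\leq k$. Then either $q=p+1$, or $n_{I_p}(x)<2n_{I_q}(x)$. In the second case $I_q=J(I_p,x)$, because the numbers $n_J(x)$ of the level $q$ subintervals of $I_p$ sum to at most $n_{I_p}(x)$. In both cases,
\begin{equation}\label{heavy}
|(S_{I_q}-S_{I_p})f_B(x)|\leq\mathcal X_B(x).
\end{equation}

\subsection{Proof of Proposition \ref{prop}}

For $j>k$ we have $x\in E_{I_j}\setminus A_{I_j}$. Hence $|S_{I_{j_1}}f(x)-S_{I_k}f(x)|\leq\cE_1(x)$. In $S_{I_k}f(x)$, substitute
\[
f=(1-\Pi_{j_0})f+\sum_{B\in\mathcal B(x)}f_B .
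\]
Recall that $x\in A_{I_j}$ for $j_0<j\leq k$. So the first term contributes at most $\cE_2(x)+\max_{I\in\cI_{j_0}}|S_I(1-\Pi_{j_0})f(x)|$.

A block $B=[p,q]$ with $p\geq k$ contributes at most $\mathcal M_B(x)$. For a block with $q\leq k$, write
\[
S_{I_k}f_B=S_{I_p}f_B+(S_{I_q}-S_{I_p})f_B+\sum_{q<j\leq k}D_{I_j}\big((1-\Pi_q)f-(1-\Pi_p)f\big).
\]
At $x$, the first term is at most $\mathcal M_B(x)$, and the second is bounded by \eqref{heavy}. The third, summed over the blocks, is at most $2\cE_2(x)$.

By Cauchy--Schwarz among the blocks of each length, for $x\in G'$,
\begin{multline*}
|S_{I_{j_1}}f(x)|\lesssim\cE_1+\cE_2+\max_{I\in\cI_{j_0}}|S_I(1-\Pi_{j_0})f|\\
+(\log L)^{1/2}\sum_{2^v\leq L}\Big(\sum_{|B|=2^v}\big(\mathcal X_B^2+\mathcal M_B^2\big)\Big)^{1/2}.
\end{multline*}
The first three terms have norm $O(\log L)$, by \eqref{E1}, Lemma \ref{decomp}(b) and \eqref{trivial}. For each $v$, the last bracket has $L^2(G')$ norm $O((\log L)^2)$, by \eqref{XB}, Lemma \ref{second} and Lemma \ref{decomp}(a). The total is $O((\log L)^{1/2+1+2})$.

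Finally, $S_{I(x)}f-S_{I_{j_1}}f$ is a sum of $j_0$ differences, one at each level above $j_1$. By \eqref{trivial} it has norm $O(\log L)$. This proves Proposition \ref{prop}, and with it Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}

The sum $\sum_i|\bS_{2^i}f-e^{4^{-i}\Delta}f|^2$ is integrable, and the heat semigroup converges almost everywhere. So $\bS_{2^i}f\to f$ almost everywhere.

Let $m_i=\max_{2^i\leq n<2^{i+1}}|\bS_nf-\bS_{2^i}f|$. For $i\geq10$, Theorem \ref{main} gives
\[
|\{m_i>t\}|\lesssim(\log i)^7t^{-2}\sum_{2^i\leq k<2^{i+1}}\|f_k\|_2^2 .
\]
Under the weighted hypothesis, this is summable in $i$ for every fixed $t>0$. For general $f\in L^2$, it is summable with $t=\varepsilon(\log i)^{7/2}$ for every $\varepsilon>0$. Both assertions follow from the Borel--Cantelli lemma. \qed

\begin{remark}\rm
The dimension matters only in Section 3. The argument needs Lemmas \ref{kakeya} and \ref{weighted} with losses that are powers of $L$. A loss $N^\varepsilon$ in either lemma would make $\log K$ comparable to $\varepsilon L$ instead of $\log L$.
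\end{remark}

\end{document}
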